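\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}[1]{\|#1\|_{H^1_0(\Omega)}}
\newcommand{\CONF}{\textup{\textsf{CONF}}}
\newcommand{\GAL}{\textup{\textsf{GAL}}}
\newcommand{\TREE}{\textup{\textsf{TREE}}}
\newcommand{\FLUX}{\textup{\textsf{FLUX}}}
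\newcommand{\DISC}{\textup{\textsf{DISC}}}
\newcommand{\RHS}{\textup{\textsf{RHS}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Instance Optimal Adaptive Finite Element Methods for\\
Elliptic Problems with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For diffusion problems whose coefficient jumps inside the cells of the mesh, Bonito, DeVore and Nochetto constructed an adaptive finite element method (AFEM) whose guaranteed rate is the slowest of the approximation rates of the solution, the right side and the coefficient. The coefficient is measured in an $L_q$ norm tied to the integrability of the gradient, and the rate degenerates when a strong singularity of the solution lies on an interface. We present an AFEM that approximates the flux instead of the coefficient, and prove that it is instance optimal: up to constants, each of its meshes is as good as the best mesh of comparable size for approximating the gradient, the flux and the load. This holds for every bounded measurable, symmetric and uniformly positive definite coefficient, in every dimension $d\ge2$ and for every polynomial degree. It requires no coarsening, higher integrability, approximation class or small parameter. For linear elements we show that no method based on cellwise statistics of the data can avoid the flux term. For the unfitted checkerboard problem we obtain the rate $n^{-1/2}$, whatever the contrast. Our argument also shows that the standard AFEM with D\"orfler marking is instance optimal.
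\end{abstract}

\section{Introduction}\label{S:intro}
This paper concerns the adaptive solution of the Dirichlet problem
\begin{equation}\label{problem}
-\dv(A\nabla u)=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
on a bounded polyhedral Lipschitz domain $\Omega\subset\R^d$, $d\ge2$. All we assume about the diffusion matrix $A$ is that it is measurable and symmetric, and that for some $0<r\le M<\infty$
\begin{equation}\label{eigen}
r|y|^2\le y^tA(x)y\le M|y|^2,\qquad y\in\R^d,\ \text{a.e. }x\in\Omega.
\end{equation}
We write $\|\cdot\|$ and $\|\cdot\|_T$ for the norms of $L_2(\Omega)$ and $L_2(T)$, and set $\Hn{v}:=\|\nabla v\|$. Every $f\in H^{-1}(\Omega)$ has the form
\begin{equation}\label{repr}
f=g-\dv F,\qquad g\in L_2(\Omega),\quad F\in L_2(\Omega)^d,
\end{equation}
and we suppose that it is given in this way. Right sides known only through approximations are covered in \S\ref{SS:disc}. In terms of the \emph{flux} $J(v):=A\nabla v-F$, the weak solution $u\in H^1_0(\Omega)$ is defined by
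\begin{equation}\label{weak}
\int_\Omega J(u)\cdot\nabla v=\int_\Omega g\,v,\qquad v\in H^1_0(\Omega).
\end{equation}

An adaptive finite element method (AFEM) produces partitions $\cT_k$ and approximations $U_k$ that are piecewise polynomials of a fixed degree $m\ge1$. Most of the theory assumes that $A$ is smooth on each cell of the initial partition $\cT_0$. Bonito, DeVore and Nochetto \cite{BDN} removed this assumption. Their algorithm \DISC{} replaces $A$ by a positive definite piecewise polynomial $\hat A$, and controls the effect on $u$ by
\begin{equation}\label{holder}
\|\nabla u\|_{L_p(\Omega)}\,\|A-\hat A\|_{L_q(\Omega)},\qquad q=\frac{2p}{p-2},\quad p>2.
\end{equation}
Suppose that $n$ bisections allow one to approximate $u$ in $H^1_0(\Omega)$, $A$ in $L_q(\Omega)$ and $f$ in $H^{-1}(\Omega)$ with errors of order $n^{-s_u}$, $n^{-s_A}$ and $n^{-s_f}$. If the subroutines of \DISC{} are class optimal, the main theorem of \cite{BDN} gives
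\begin{equation}\label{BDNrate}
\Hn{u-U_k}\le C(\#\cT_k-\#\cT_0)^{-s},\qquad s=\min(s_u,s_A,s_f).
\end{equation}
The survey \cite{BCNV} treats unfitted discontinuities by the same two-step approach. It needs an exponent $p>2$ and a bound for $\|\nabla u\|_{L_p(\Omega)}$, and it concerns algebraic rates only. Moreover, \eqref{holder} ignores where $\nabla u$ is large. For the checkerboard problem with a singularity $|x|^\alpha$ it leads to $s_A<\alpha/2$, although $s_u=1/2$; see \cite[\S6.2]{BDN}.

Our first aim is an error analysis that does without \eqref{holder}. Fix a degree $\ell\ge m-1$, and let $\Pi_T$ be the $L_2(T)$ projection onto polynomials of degree at most $\ell$, applied componentwise. The \emph{total error} of a partition $\cP$ is defined by
\begin{equation}\label{total}
\cE(\cP)^2:=\sum_{T\in\cP}\Big(\inf_{P\in\mathbb P_m}\|\nabla(u-P)\|_T^2+\|J(u)-\Pi_TJ(u)\|_T^2+h_T^2\|g-\Pi_Tg\|_T^2\Big),
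\end{equation}
where $h_T:=|T|^{1/d}$. The coefficient enters only through the product $A\nabla u$. In \S\ref{S:comparison} we give a computable estimator equivalent to $\cE$, and show that the benefit of any refinement with a much smaller total error can be detected from the current Galerkin solution alone.

Our second and main aim is to replace \eqref{BDNrate} by a bound that holds for each individual problem at each step. Let $\sigma_n$ be the minimum of $\cE(\cP)$ over all partitions obtained from $\cT_0$ by at most $n$ bisections. In \S\ref{S:flux} we formulate an AFEM, called \FLUX, and prove in Theorem \ref{T:main} that it is \emph{instance optimal}:
\begin{equation}\label{goal}
\Hn{u-U_k}+\cE(\cT_k)\le C\sigma_n\qquad\text{whenever}\qquad \#\cT_k-\#\cT_0\ge Cn .
\end{equation}
The constant depends on the data only through $r$ and $M$. The partitions are nested, and the marking parameter is arbitrary in $(0,1]$. As in \cite{BDN}, we assume that local integrals of the data are available and that the linear systems are solved exactly.

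Instance optimality is stronger than optimality in approximation classes. It was first obtained with the help of repeated coarsening \cite{BDD}. Without coarsening, Diening, Kreuzer and Stevenson \cite{DKS} proved it for the Poisson problem in two dimensions with a modified maximum marking; see \cite{IP,KS} for higher degrees and nonconforming elements, also with $d=2$. Recently, Feischl, Gr\"a{\ss}le and Niederkofler \cite{FGN} proved it for the accepted meshes of a space-time method that proceeds in phases. For the standard AFEM with D\"orfler marking \cite{Dor}, optimal \emph{rates} are due to \cite{Ste07,CKNS} for small marking parameters and, for the Poisson problem, to Diening and Storn \cite{DS} for all parameters less than one. Li \cite{Li} proved optimal rates for maximum marking in all dimensions. To our knowledge, a bound like \eqref{goal} without coarsening is new for unfitted coefficients in any dimension, and for $d\ge3$ it is new even for the Laplacian. The step from rates to instances is a short counting argument, given in \S\ref{SS:count}. It also shows that these standard methods are instance optimal (Corollary \ref{C:standard}).

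The last two sections examine the flux term in \eqref{total}. In \S\ref{S:role} we recover \eqref{BDNrate} for all admissible $p$ at once, and prove for linear elements that the flux has to be resolved in order to guarantee a given accuracy. In \S\ref{S:interface} we derive rates for interface problems that depend neither on $p$ nor on the contrast $M/r$.

\section{Comparison Argument}\label{S:comparison}
In this section we introduce the estimator and compare it with the total error of an arbitrary refinement. Unless stated otherwise, constants depend only on $\cT_0$, $m$, $\ell$, $r$ and $M$.

\subsection{Partitions and finite element spaces}\label{SS:partitions}
Let $\cT_0$ be a conforming partition of $\Omega$ into closed simplices, labeled for newest vertex bisection as in \cite{BDD,Ste08} or \cite{DGS}. Repeated bisection generates a forest of uniformly shape regular simplices, which we call \emph{cells}. A \emph{partition} $\cP$ is the result of finitely many bisections of $\cT_0$; it may have hanging nodes. It is determined by the set $\Lambda(\cP)$ of all cells that were bisected to create it, and every finite set of cells that contains the ancestors of its members arises in this way. We write $\cP\le\cP'$ if $\Lambda(\cP)\subset\Lambda(\cP')$, and put
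\[
n(\cP):=\#\Lambda(\cP)=\#\cP-\#\cT_0,\qquad n(\cP|\cP'):=\#\big(\Lambda(\cP)\setminus\Lambda(\cP')\big).
\]
The overlay $\cP\vee\cP'$ and the common coarsening $\cP\wedge\cP'$ correspond to the union and the intersection of $\Lambda(\cP)$ and $\Lambda(\cP')$. A cell of $\cP\wedge\cP'$ has all its ancestors in both sets, and is itself missing from at least one of them. Hence, as sets of cells,
\begin{equation}\label{meet}
\cP\wedge\cP'\subset\cP\cup\cP'.
\end{equation}

We use three standard facts about bisection \cite{BDD,Ste08,CKNS,DGS}. First, the overlay of two conforming partitions is conforming. Second, each $\cP$ has a conforming refinement $\CONF(\cP)$ that is smallest with respect to $\le$. It follows that $\cT\wedge\cT'$ is conforming when $\cT$ and $\cT'$ are, because both refine $\CONF(\cT\wedge\cT')$. Third, if $\cP_j\ge\cT_j$ and $\cT_{j+1}=\CONF(\cP_j)$ for $0\le j<k$, then
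\begin{equation}\label{closure}
n(\cT_k)\le C_0\sum_{j=0}^{k-1}n(\cP_j|\cT_j).
\end{equation}
This is usually stated for marked cells of the current conforming partition. To obtain \eqref{closure}, go through $\Lambda(\cP_j)\setminus\Lambda(\cT_j)$ with parents before children, mark each cell that has not yet been bisected, and restore conformity each time.

For conforming $\cT$, let $\V(\cT)\subset H^1_0(\Omega)$ be the space of continuous piecewise polynomials of degree at most $m$. The Galerkin solution $U=\GAL(\cT)\in\V(\cT)$ satisfies \eqref{weak} for all $v\in\V(\cT)$.

\subsection{The total error and its estimator}
For a cell $T$ we set
\[
E(v,T):=\inf_{P\in\mathbb P_m}\|\nabla(v-P)\|_T,\qquad \osc(T):=h_T\|g-\Pi_Tg\|_T .
\]
These quantities, and $\rho$ and $\zeta$ below, are extended to sets of cells by taking the square root of the sum of squares. We denote by $\Pi_\cP$ the projection that equals $\Pi_T$ on each $T\in\cP$. None of the three terms in \eqref{total} increases under bisection. Together with \eqref{meet}, this gives
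\begin{equation}\label{lattice}
\cE(\cP\vee\cP')\le\cE(\cP),\qquad \cE(\cP\wedge\cP')\le\cE(\cP)+\cE(\cP').
\end{equation}
Since piecewise constants are dense in $L_2(\Omega)$, there are conforming partitions with arbitrarily small total error.

Fix a conforming $\cT$, and let $U=\GAL(\cT)$ and $Q:=\Pi_\cT J(U)$. The discrete flux $J(U)$ need have neither a divergence in $L_2(T)$ nor traces, so we form the residual with $Q$ and keep the remainder separately:
\[
\rho(T)^2:=h_T^2\|g+\dv Q\|_T^2+h_T\|[Q]\|_{L_2(\partial T\cap\Omega)}^2,\qquad
\zeta(T):=\|J(U)-\Pi_TJ(U)\|_T .
\]
Here $[Q]$ is the jump of the normal component. We define $\rho(T)$ for $T\in\cT$, and $\zeta(T)$ also for all descendants of these cells. The \emph{estimator} $\eta(\cT)$, and the \emph{gain} $G(\cP)$ of a partition $\cP\ge\cT$, are given by
\begin{equation}\label{gain}
\eta(\cT)^2:=\rho(\cT)^2+\zeta(\cT)^2,\qquad
G(\cP):=\rho(\cT\setminus\cP)^2+\|(\Pi_\cP-\Pi_\cT)J(U)\|^2 .
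\end{equation}
The gain does not decrease when $\cP$ is refined. By orthogonality,
\begin{equation}\label{pyth}
\zeta(\cT)^2=\zeta(\cP)^2+\|(\Pi_\cP-\Pi_\cT)J(U)\|^2 .
\end{equation}

For $T\in\cT$, let $\cN(T)$ be the set of $T'\in\cT$ such that some cell of $\cT$ intersects both $T$ and $T'$. This relation is symmetric, and $\#\cN(T)\le C_N$ by shape regularity. Veeser \cite[\S3.3]{Vee} proved that there is a $V\in\V(\cT)$ with
\begin{equation}\label{veeser}
\|\nabla(u-V)\|_T^2\le C\sum_{T'\in\cT,\ T'\cap T\ne\emptyset}E(u,T')^2,\qquad T\in\cT.
\end{equation}
His hypothesis that stars are connected through faces holds because $\Omega$ is Lipschitz. Subtracting from $u-V$ its Scott--Zhang interpolant \cite{SZ}, we obtain $w\in H^1_0(\Omega)$ such that
\begin{equation}\label{w}
u-w\in\V(\cT),\qquad h_T^{-1}\|w\|_T+\|\nabla w\|_T\le CE(u,\cN(T)),\quad T\in\cT.
\end{equation}

\begin{lemma}[a posteriori bounds]\label{L:apost}
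The error $z:=u-U$ satisfies
\begin{gather}
r\|\nabla z\|^2\le C\sum_{T\in\cT}\rho(T)E(u,\cN(T))+\Big|\int_\Omega(J(U)-Q)\cdot\nabla z\Big|,\label{basic}\\
\|\nabla z\|+\cE(\cT)\le C_U\,\eta(\cT),\label{upper}\\
\rho(\cT)\le C\big(\|\nabla z\|+\zeta(\cT)+\osc(\cT)\big).\label{lower}
\end{gather}
\end{lemma}

\begin{proof}
Since $z-w\in\V(\cT)$, Galerkin orthogonality and \eqref{weak} give
\[
r\|\nabla z\|^2\le\int_\Omega A\nabla z\cdot\nabla w
=\int_\Omega\big(gw-Q\cdot\nabla w\big)-\int_\Omega(J(U)-Q)\cdot\nabla w .
\]
In the first integral on the right we integrate by parts on each cell, and use the scaled trace inequality and \eqref{w}. In the second we may replace $w$ by $z$, because $\nabla(z-w)$ is a piecewise polynomial of degree at most $m-1\le\ell$. This proves \eqref{basic}.

As $E(u,T)\le\|\nabla z\|_T$ for $T\in\cT$, it follows that $\|\nabla z\|\le C\eta(\cT)$. Moreover, $\|J(u)-\Pi_\cT J(u)\|\le\zeta(\cT)+M\|\nabla z\|$. Finally, $\dv Q$ has degree at most $\ell$ on each cell, so that
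\begin{equation}\label{oscrho}
\osc(T)\le\rho(T),\qquad T\in\cT.
\end{equation}
These bounds yield \eqref{upper}.

The functional $R(v):=\int_\Omega(gv-Q\cdot\nabla v)$ has element residuals $g+\dv Q$ and polynomial face residuals $[Q]$. The usual bubble function argument \cite{Ver} therefore gives $\rho(\cT)\le C(\|R\|_{H^{-1}(\Omega)}+\osc(\cT))$. By \eqref{weak}, $\|R\|_{H^{-1}(\Omega)}\le\|J(u)-Q\|\le M\|\nabla z\|+\zeta(\cT)$, and \eqref{lower} follows.
\end{proof}

\subsection{The comparison theorem}
The next result plays the role of Stevenson's comparison principle \cite{Ste07}. One bisection need not reduce $\zeta(T)$ at all when $A$ is rough. For this reason the gain takes the whole depth of the refinement into account.

\begin{theorem}[comparison theorem]\label{T:comparison}
There is a constant $C_1\ge1$ with the following property. For each conforming $\cT$ and each $\cP\ge\cT$ there is a $\cP^+\ge\cP$ with $n(\cP^+|\cT)\le C_N\,n(\cP|\cT)$ and
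\begin{equation}\label{comp}
\eta(\cT)\le C_1\big(G(\cP^+)^{1/2}+\cE(\cP)\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\cR:=\cT\setminus\cP$ and $\cR^+:=\bigcup_{T\in\cR}\cN(T)$, and define $\cP^+$ by $\Lambda(\cP^+)=\Lambda(\cP)\cup\cR^+$. The bound for $n(\cP^+|\cT)$ holds because $\#(\cR^+\setminus\cR)\le(C_N-1)\#\cR$ and $\cR\subset\Lambda(\cP)\setminus\Lambda(\cT)$. We write $\eta:=\eta(\cT)$ and $X:=G(\cP^+)^{1/2}+\cE(\cP)$, and estimate the right side of \eqref{basic}.

If $T\in\cT\setminus\cR^+$, then $\cN(T)$ does not meet $\cR$, and so $\cN(T)\subset\cP$. Splitting the sum accordingly and using \eqref{upper}, we get
\[
\sum_{T\in\cT}\rho(T)E(u,\cN(T))\le C\rho(\cR^+)\,\cE(\cT)+C\rho(\cT)\,\cE(\cP)\le C\eta X .
\]
Since $\Pi_\cP\nabla U=\nabla U$, the integral in \eqref{basic} equals
\[
\int_\Omega(\Pi_\cP-\Pi_\cT)J(U)\cdot\nabla z+\int_\Omega\big(J(U)-\Pi_\cP J(U)\big)\cdot\big(\nabla u-\Pi_\cP\nabla u\big).
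\]
Its absolute value is at most $G(\cP)^{1/2}\|\nabla z\|+\zeta(\cP)E(u,\cP)\le C\eta X$. Consequently
\begin{equation}\label{zX}
\|\nabla z\|\le C(\eta X)^{1/2}.
\end{equation}

Next, $\zeta(\cP)\le\cE(\cP)+M\|\nabla z\|$, so \eqref{pyth} gives $\zeta(\cT)\le X+M\|\nabla z\|$. By \eqref{oscrho}, $\osc(\cT)\le\rho(\cR)+\osc(\cT\cap\cP)\le X$. Inserting these bounds and \eqref{zX} into \eqref{lower}, we arrive at $\eta\le CX+C(\eta X)^{1/2}$. Young's inequality completes the proof.
\end{proof}

If $\cP=\cT$, then $\cP^+=\cT$ and the gain vanishes. With \eqref{lattice} and \eqref{upper} we conclude that, for conforming $\cT\le\cT'$,
\begin{equation}\label{mono}
\eta(\cT')\le C_1\cE(\cT')\le C_1\cE(\cT)\le C_1C_U\,\eta(\cT).
\end{equation}

\section{Adaptive Finite Element Methods}\label{S:afem}
The analysis of our AFEM has three parts. We first find a refinement with a large gain at nearly minimal cost. We then show that large gains reduce the estimator, and finally we add up the costs.

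\subsection{Marking by tree approximation}\label{SS:tree}
Let $e\ge0$ be a function on the cells of $\cT$ and their descendants. Assume that it is \emph{subadditive}, that is, $e(T_1)+e(T_2)\le e(T)$ for the children $T_1,T_2$ of $T$. For $\cP\ge\cT$ put $e(\cP):=\sum_{T\in\cP}e(T)$. Define $\tilde e(T):=0$ if $e(T)=0$, and otherwise
\[
\frac1{\tilde e(T)}:=\sum_{T'}\frac1{e(T')},
\]
where $T'$ runs through $T$ and its ancestors up to and including the one in $\cT$. Starting from $\cP^0:=\cT$, let $\cP^{N+1}$ arise from $\cP^N$ by bisecting one cell with the largest value of $\tilde e$. This is Binev's version \cite{Bin} of the tree algorithm of Binev and DeVore \cite{BD}. The following estimate is essentially his. We include a proof because we start from many roots.

\begin{lemma}[near best trees]\label{L:tree}
If $\cP\ge\cT$ and $N>n:=n(\cP|\cT)$, then
\[
e(\cP^N)\le\frac N{N-n}\,e(\cP).
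\]
\end{lemma}

\begin{proof}
Let $t:=\max_{T\in\cP^N}\tilde e(T)$. If $t=0$, then $e(\cP^N)=0$, so we assume $t>0$. Since $\tilde e$ does not increase from parent to child, all $N$ bisected cells have $\tilde e\ge t$.

The cells of $\cP^N$ that lie in a cell of $\cP$ contribute at most $e(\cP)$ to $e(\cP^N)$. Any other $T\in\cP^N$ belongs to $\Lambda(\cP)\setminus\Lambda(\cT)$, and so do all $T'$ in the definition of $\tilde e(T)$. If $e(T)>0$, then $e(T)\le t\,e(T)/\tilde e(T)=t\sum_{T'}e(T)/e(T')$. We sum over these $T$ and interchange the sums. By subadditivity each $T'$ contributes at most $t$, whence
\begin{equation}\label{tree1}
e(\cP^N)\le e(\cP)+tn .
\end{equation}

Let $b(T)$ be the number of cells of $\Lambda(\cP^N)$ contained in $T$. We claim that each of the $N$ bisected cells satisfies
\[
b(T)\le1+e(T)\Big(\frac1t-\frac1{\tilde e(T)}\Big).
\]
We argue by induction from children to parents. For a child $T_i$ that was bisected, the claim reads $b(T_i)\le e(T_i)(1/t-1/\tilde e(T))$. This is also true for a child that was not bisected, since $\tilde e(T)\ge t$. The claim for $T$ now follows from $b(T)=1+b(T_1)+b(T_2)$ and subadditivity. As $\tilde e\le e$, we deduce $b(T)\le e(T)/t$ for every $T\in\cP$. The set $\Lambda(\cP^N)\setminus\Lambda(\cP)$ has at least $N-n$ members, and each lies in a cell of $\cP$. Thus $t(N-n)\le e(\cP)$, and \eqref{tree1} gives the assertion.
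\end{proof}

Given a conforming $\cT$ and $U=\GAL(\cT)$, we apply this to the subadditive function
\[
e(T):=\begin{cases}\rho(T)^2+\zeta(T)^2,& T\in\cT,\\ \zeta(T)^2,& T\text{ a proper descendant of a cell of }\cT.\end{cases}
\]
By \eqref{pyth}, we have $e(\cP)=\eta(\cT)^2-G(\cP)$. For $\theta\in(0,1]$ and a \emph{budget} $B\in\{1,2,\dots,\infty\}$, the routine
\[
\cP=\TREE(\cT,U,\theta,B)
\]
returns the first $\cP^N$ for which $G(\cP^N)\ge\theta\,\eta(\cT)^2$ or $N=B$.

\begin{lemma}[cost of a fixed gain]\label{L:mark}
Let $\theta_*:=1/(8C_1^2)$ and $C_2:=\lceil C_N/\theta_*\rceil$. Suppose that $\eta(\cT)>0$ and that a partition $\cS$ satisfies $\cE(\cS)\le\eta(\cT)/(2C_1)$. Then $n(\cS|\cT)\ge1$, and
\[
G(\cP^N)\ge\theta_*\,\eta(\cT)^2\qquad\text{for all }N\ge C_2\,n(\cS|\cT).
\]
\end{lemma}

\begin{proof}
Theorem \ref{T:comparison}, applied to $\cP=\cS\vee\cT$, provides $\cP^+\ge\cT$ with
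\begin{equation}\label{Pplus}
n(\cP^+|\cT)\le C_N\,n(\cS|\cT),\qquad G(\cP^+)\ge2\theta_*\,\eta(\cT)^2 .
\end{equation}
In particular $\cP^+\ne\cT$, so $n(\cS|\cT)\ge1$. Since $n(\cP^+|\cT)\le\theta_*N$, Lemma \ref{L:tree} yields
\[
e(\cP^N)\le\frac{1-2\theta_*}{1-\theta_*}\,\eta(\cT)^2\le(1-\theta_*)\,\eta(\cT)^2.\qedhere
\]
\end{proof}

\subsection{Decay of the estimator}
For a sequence of nested conforming partitions $\cT_k$ we write $U_k:=\GAL(\cT_k)$ and $\eta_k:=\eta(\cT_k)$, and denote by $G_k$ the gain relative to $\cT_k$. The proof below adapts the contraction argument of Casc\'on, Kreuzer, Nochetto and Siebert \cite{CKNS}. The additional point is that the change of $Q$ caused by refining the projection is paid for by the decrease of $\zeta$.

\begin{lemma}[summability]\label{L:sum}
For each $\vartheta\in(0,1]$ there is a constant $C_\vartheta$ with the following property. If $G_k(\cT_{k+1})\ge\vartheta\eta_k^2$ for $a\le k\le b$, then $\sum_{k=a}^b\eta_k^2\le C_\vartheta\,\eta_a^2$.
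\end{lemma}

\begin{proof}
Let $Q_k$, $\rho_k$ and $\zeta_k$ be the projected flux and the two parts of the estimator on $\cT_k$. Fix $k\in[a,b]$ and put
\[
\delta:=\|\nabla(U_{k+1}-U_k)\|,\qquad D:=\|(\Pi_{\cT_{k+1}}-\Pi_{\cT_k})J(U_k)\|,\qquad \bar\rho:=\rho(\cT_k\setminus\cT_{k+1}),
\]
so that $G_k(\cT_{k+1})=\bar\rho^2+D^2$. By \eqref{pyth} and the triangle inequality,
\begin{equation}\label{red1}
\zeta_{k+1}\le(\zeta_k^2-D^2)^{1/2}+M\delta,\qquad \|Q_{k+1}-Q_k\|\le D+M\delta .
\end{equation}
The field $Q_k$ has no jumps inside the cells of $\cT_k$, and a bisection multiplies $h_T$ by $2^{-1/d}$. Hence the squared residual indicators formed on $\cT_{k+1}$ with $Q_k$ add up to at most $\rho_k^2-\lambda\bar\rho^2$, where $\lambda:=1-2^{-1/d}$. Inverse estimates for the piecewise polynomial $Q_{k+1}-Q_k$ then give
\begin{equation}\label{red2}
\rho_{k+1}\le(\rho_k^2-\lambda\bar\rho^2)^{1/2}+C_I(D+M\delta).
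\end{equation}

Let $\tau:=\lambda\vartheta/2$, and choose $\gamma\in(0,\frac12]$ with $2\gamma(1+\tau^{-1})C_I^2\le\frac12$. We square \eqref{red1} and \eqref{red2}, and use Young's inequality with parameters $\gamma\tau$ and $\tau$. With constants that now depend on $\vartheta$, we obtain
\begin{align*}
\zeta_{k+1}^2&\le\zeta_k^2+\gamma\tau\zeta_k^2-D^2+C\delta^2,\\
\gamma\rho_{k+1}^2&\le\gamma\rho_k^2+\gamma\tau\rho_k^2-\gamma\lambda\bar\rho^2+\tfrac12D^2+C\delta^2 .
\end{align*}
Since $\gamma\lambda\bar\rho^2+\frac12D^2\ge\gamma\lambda\vartheta\eta_k^2=2\gamma\tau\eta_k^2$, the sum of these inequalities gives
\[
\zeta_{k+1}^2+\gamma\rho_{k+1}^2\le\zeta_k^2+\gamma\rho_k^2-\gamma\tau\eta_k^2+C'\delta^2 .
\]
Let $y_k:=\|A^{1/2}\nabla(u-U_k)\|^2$. Galerkin orthogonality implies $r\delta^2\le y_k-y_{k+1}$. Therefore $\Phi_k:=\zeta_k^2+\gamma\rho_k^2+C'y_k/r$ satisfies $\gamma\tau\eta_k^2\le\Phi_k-\Phi_{k+1}$. We sum over $k$ and note that $\Phi_a\le C\eta_a^2$ by \eqref{upper}.
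\end{proof}

\subsection{Counting bisections}\label{SS:count}
In the usual proofs of optimality, the cost of each step is bounded by the full size of a comparison partition. The resulting sum is dominated by its last term when these sizes grow geometrically, which is where approximation classes enter. We instead charge each stage only for those bisections of one comparison partition that the algorithm itself is about to perform. Each of them is then charged a bounded number of times.

This was suggested by the analysis of orthogonal matching pursuit in \cite{Zha}, which keeps track of the part of the best support that has not yet been selected. The property of $\cE$ that we need is the second inequality in \eqref{lattice}. It is a simple relative of the lower diamond estimate of \cite{DKS}, where the lattice of partitions is also central.

\begin{lemma}[counting lemma]\label{L:count}
Let $\hat\cT_0\le\hat\cT_1\le\cdots$ be conforming partitions, and let $\eps_i,W_i\ge0$ be numbers with $\eps_{i+1}\le\eps_i/2$ and $\cE(\hat\cT_i)\le C_U\eps_i$. Suppose that there are $\kappa,C_3>0$ such that, for all $i$ and all conforming $\cS$,
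\begin{equation}\label{hyp}
\cE(\cS)\le\kappa\eps_i\qquad\Longrightarrow\qquad W_i\le C_3\,n(\cS|\hat\cT_i).
\end{equation}
Let $\nu\ge1$ be an integer with $2^{-\nu}C_U\le\kappa/2$. Then, for every $I\ge0$ and every conforming $\cT^*$ with $\cE(\cT^*)\le\kappa\eps_I/2$,
\[
\sum_{i=0}^IW_i\le\nu\,C_3\,n(\cT^*).
\]
\end{lemma}

\begin{proof}
For $i\le I$, the partition $\cS_i:=\cT^*\wedge\hat\cT_{i+\nu}$ is conforming. By \eqref{lattice},
\[
\cE(\cS_i)\le\cE(\cT^*)+\cE(\hat\cT_{i+\nu})\le\kappa\eps_I/2+2^{-\nu}C_U\eps_i\le\kappa\eps_i .
\]
The numbers $a_j:=\#\big(\Lambda(\cT^*)\cap\Lambda(\hat\cT_j)\big)$ are nondecreasing and lie in $[0,n(\cT^*)]$, and $n(\cS_i|\hat\cT_i)=a_{i+\nu}-a_i$. Hence \eqref{hyp} gives
\[
\sum_{i=0}^IW_i\le C_3\sum_{i=0}^I(a_{i+\nu}-a_i)=C_3\sum_{j=0}^{\nu-1}(a_{I+1+j}-a_j)\le\nu\,C_3\,n(\cT^*).\qedhere
\]
\end{proof}

\section{AFEM for Rough Diffusion Matrices: \FLUX}\label{S:flux}
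We can now state the algorithm. Given $\cT_0$ and $\theta\in(0,1]$, it computes $U_0=\GAL(\cT_0)$ and sets $k:=0$, $B:=1$ and $\eps:=\eta_0$. As long as $\eta_k>0$, it repeats the following step.
\begin{tabbing}
\hspace*{12mm}\=\kill
\>$\cP_k=\TREE(\cT_k,U_k,\theta,B)$\\
\>$\cT_{k+1}=\CONF(\cP_k)$\\
\>$U_{k+1}=\GAL(\cT_{k+1})$\\
\>\texttt{if} $\eta_{k+1}\le\eps/2$ \texttt{then} $(\eps,B)\leftarrow(\eta_{k+1},1)$ \texttt{else} $B\leftarrow2B$\\
\>$k\leftarrow k+1$.
\end{tabbing}
The budget is doubled until the estimator has been halved, and is then reset. Its only purpose is to make knowledge of $\theta_*$ unnecessary. In contrast with the methods of \cite{BDN,BCNV,CR}, there is no separate marking for the data. Since $A$ is never replaced, there is also no need to restore positive definiteness.

\begin{theorem}[instance optimality of \FLUX]\label{T:main}
Let $A$ be measurable and symmetric and satisfy \eqref{eigen}, let $f$ be given by \eqref{repr}, and let $0<\theta\le1$. There are positive constants $c_4$, $C_4$ and $C_5$, depending only on $\cT_0,m,\ell,r,M$ and $\theta$, such that the iterates of \FLUX{} have the following properties.
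\begin{itemize}
\item[\rm(i)] We have $\Hn{u-U_k}\le C_U\eta_k$. Either the algorithm stops with $U_k=u$, or $\eta_k\to0$.
\item[\rm(ii)] If $k\ge1$ and $\cP$ is any partition with $\cE(\cP)\le c_4\eta_{k-1}$, then $n(\cT_k)\le C_4\,n(\cP)$.
\item[\rm(iii)] For all $k,n\ge0$ with $\#\cT_k-\#\cT_0\ge2C_4n$,
\[
\Hn{u-U_k}+\cE(\cT_k)\le C_5\,\sigma_n .
\]
\end{itemize}
If $\theta\le\theta_*$, the same holds when $B=\infty$ is used in every step.
\end{theorem}

\begin{proof}
We group the steps into phases. Let $k_0:=0$ and $\eps_i:=\eta_{k_i}$, and let $k_{i+1}$ be the first $k>k_i$ with $\eta_k\le\eps_i/2$. Phase $i$ consists of the steps $k_i\le k<k_{i+1}$. We put
\[
\hat\cT_i:=\cT_{k_i},\qquad W_i:=\sum_{k_i\le k<k_{i+1}}n(\cP_k|\cT_k).
\]
If $\eps_i=0$, the algorithm stops, and we set $\hat\cT_j:=\hat\cT_i$ and $\eps_j:=W_j:=0$ for $j\ge i$.

Let us first show that each phase is finite and that \eqref{hyp} holds with $\kappa:=1/(4C_1)$. Assume $\eps_i>0$. By \eqref{mono}, every step $k$ of phase $i$ satisfies
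\begin{equation}\label{window}
\eps_i/2<\eta_k\le C_1C_U\,\eps_i .
\end{equation}
Call step $k$ \emph{effective} if $G_k(\cT_{k+1})\ge\vartheta\eta_k^2$, where $\vartheta:=\min(\theta,\theta_*)$. By Lemma \ref{L:sum} and \eqref{window}, a phase contains at most $L:=\lceil4C_\vartheta C_1^2C_U^2\rceil$ consecutive effective steps.

Let $\cS$ be any conforming partition with $\cE(\cS)\le\kappa\eps_i$; such partitions exist. Put $n_\cS:=n(\cS|\hat\cT_i)$. At each step of the phase we have $\cE(\cS)\le\eta_k/(2C_1)$ and $n(\cS|\cT_k)\le n_\cS$. Lemma \ref{L:mark} shows that $n_\cS\ge1$, and that the gain in \TREE{} is at least $\theta_*\eta_k^2$ once $C_2n_\cS$ bisections have been made. Therefore every step with $B\ge C_2n_\cS$ is effective, whichever of the two stopping rules applies.

Step $k_i+j$ of the phase has budget $2^j$. Let $j_0\ge0$ be the smallest integer with $2^{j_0}\ge C_2n_\cS$. Then the phase has at most $j_0+L$ steps, and
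\[
W_i\le2^{j_0+L}\le2^{L+1}C_2\,n_\cS .
\]
If instead $B=\infty$ and $\theta\le\theta_*$, then every step is effective and \TREE{} makes at most $C_2n_\cS$ bisections. The phase then has at most $L$ steps, and $W_i\le LC_2n_\cS$. This proves \eqref{hyp} in both cases. Assertion (i) follows from \eqref{upper} and \eqref{window}.

Next, we prove (ii) with $c_4:=\kappa/(2C_1C_U)$. Let step $k-1$ belong to phase $I$, and let $\cT^*:=\CONF(\cP)$. By \eqref{window}, $\cE(\cT^*)\le c_4\eta_{k-1}\le\kappa\eps_I/2$. Lemma \ref{L:count} and two applications of \eqref{closure} give
\[
n(\cT_k)\le C_0\sum_{i=0}^IW_i\le C_0\nu C_3\,n(\cT^*)\le C_0^2\nu C_3\,n(\cP)=:C_4\,n(\cP).
\]

It remains to prove (iii). If $k=0$, then $n=0$ and $\eta_0\le C_1\sigma_0$ by \eqref{mono}. If $k\ge1$, then $n(\cT_k)\ge1$ because every step bisects a cell, and so $n(\cT_k)>C_4n$. By (ii), every $\cP$ with $n(\cP)\le n$ has $\cE(\cP)>c_4\eta_{k-1}$. Hence $\eta_k\le C_1C_U\eta_{k-1}\le C_1C_Uc_4^{-1}\sigma_n$. In both cases \eqref{upper} concludes the proof.
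\end{proof}

\begin{remark}[information and work]\label{R:work}
The algorithm uses the data only through integrals over cells of polynomials multiplied by $g$, $g^2$, the entries of $A$ and $F$, and the pairwise products of these entries. The computation of $U_k$ and $\eta_k$, with all earlier steps, involves only the $\#\cT_0+2n(\cT_k)$ cells in $\cT_k\cup\Lambda(\cT_k)$. Thus Theorem \ref{T:main} also bounds the number of data evaluations; no finer auxiliary mesh is used. The price of not knowing $\theta_*$ is a factor $2^{L+1}$ instead of $L$ in $C_4$, and a logarithmic instead of a bounded number of linear systems per phase. We do not analyze quadrature errors or inexact solvers.
\end{remark}

The counting lemma also applies to the classical algorithms. Let $g=f\in L_2(\Omega)$ and $F=0$, let $A$ be a piecewise polynomial of degree $m_A$ over $\cT_0$, and take $\ell=m-1+m_A$. Then $\zeta=0$ and $\eta$ is the usual residual estimator. By \eqref{upper}, \eqref{lower} and \eqref{mono}, $\cE(\cT)$ is equivalent to the usual total error $\Hn{u-U}+\osc(\cT)$. The standard AFEM marks a set $\cM_k\subset\cT_k$, refines the marked cells, and restores conformity.

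\begin{cor}[instance optimality of standard AFEMs]\label{C:standard}
In this setting, assertions {\rm(i)--(iii)} of Theorem \ref{T:main} hold for the standard AFEM, for every $d\ge2$, in each of the following cases.
\begin{itemize}
\item[\rm(a)] $\cM_k$ is a set of minimal cardinality with $\rho(\cM_k)^2\ge\theta\eta_k^2$, marked cells are bisected once, and $0<\theta\le\theta_*$.
\item[\rm(b)] $A=I$, marking and refinement are as in {\rm(a)}, and $0<\theta<1$.
\item[\rm(c)] $A=I$, $m=1$, $\cM_k=\{T\in\cT_k:\rho(T)\ge\theta\max_{T'\in\cT_k}\rho(T')\}$ with $0<\theta\le1$, and marked cells are refined as in \cite{Li}, by a fixed number of generations that creates a vertex inside each of their $(d-1)$-faces.
\end{itemize}
\end{cor}

\begin{proof}
We define phases as before. It suffices to show that they are finite and satisfy \eqref{hyp} for some $\kappa$, since the rest of the proof of Theorem \ref{T:main} uses nothing else about the algorithm. Let $\eps_i>0$, let $\cS$ be conforming with $\cE(\cS)\le\kappa\eps_i$, and let $k$ be a step of phase $i$. In cases (a) and (b), Lemma \ref{L:sum} with $\vartheta=\theta$ bounds the length of the phase, so we only need $\#\cM_k\le Cn_\cS$.

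In case (a) we take $\kappa=1/(4C_1)$. By \eqref{Pplus}, the set $\cT_k\setminus\cP^+$ has at most $C_Nn_\cS$ members and satisfies the marking criterion.

In case (b) we use the extended comparison lemma of Diening and Storn \cite[\S\S2.3 and 3]{DS}. It provides $\kappa_\theta,K_\theta>0$ with the following property: if $\cT'\ge\cT_k$ is conforming and $\eta(\cT')^2\le\kappa_\theta\eta_k^2$, then some set of at most $K_\theta(\#\cT'-\#\cT_k)$ cells satisfies the marking criterion. For $\cT'=\cS\vee\cT_k$ we have $\#\cT'-\#\cT_k\le n_\cS$ and $\eta(\cT')\le C_1\cE(\cS)\le2C_1\kappa\eta_k$. So $\kappa=\kappa_\theta^{1/2}/(2C_1)$ will do.

In case (c) we again take $\kappa=1/(4C_1)$. Then \eqref{Pplus} implies $\max_{T\in\cT_k}\rho(T)^2\ge c\,\eps_i^2/n_\cS$. Li \cite[\S4.2]{Li} proves that
\[
\rho(\cM_k)^2\le C(H_k-H_{k+1}),\qquad H_k:=\Hn{u-U_k}^2+\sum_{T\in\cT_k}h_T^2\|f\|_T^2 .
\]
Hence $\theta^2\,\#\cM_k\le Cn_\cS\,\eps_i^{-2}(H_k-H_{k+1})$. We sum over the phase and use $H_{k_i}\le C\eps_i^2$, which follows from \eqref{upper} and $m=1$. This gives $W_i\le Cn_\cS$. The phase is finite because each step marks a cell.
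\end{proof}

\section{The Role of the Flux}\label{S:role}
We now relate $\cE$ to the quantities in \eqref{BDNrate}, and show that the flux term is not an artifact of the algorithm.

\subsection{Comparison with \DISC}\label{SS:disc}
Let $\cA^s$, $\cM^s(L_q(\Omega))$ and $\cB^s(H^{-1}(\Omega))$ be the classes of \cite{BDN}. They consist of those $u$, $A$ and $f$ that can be approximated with error $O(n^{-s})$, in $H^1_0(\Omega)$, $L_q(\Omega)$ and $H^{-1}(\Omega)$, by piecewise polynomials of degrees $m$, $m_A$ and $m_f$ over partitions with $n(\cP)\le n$. We put
\[
\cE_0(\cP):=E(u,\cP)+\|A\nabla u-\Pi_\cP(A\nabla u)\|,
\]
which does not depend on a representation \eqref{repr}.

\begin{prop}[flux and coefficient]\label{P:Lq}
Let $\ell\ge m-1+m_A$, $2\le p\le\infty$ and $1/p+1/q=1/2$. If $\nabla u\in L_p(\Omega)$ and $\hat A$ is any piecewise polynomial matrix of degree at most $m_A$ over $\cP$, then
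\[
\cE_0(\cP)\le C\big(E(u,\cP)+\|\nabla u\|_{L_p(\Omega)}\|A-\hat A\|_{L_q(\Omega)}\big).
\]
\end{prop}

\begin{proof}
Let $\bar A$ be the cellwise $L_2$ projection of $A$ onto polynomials of degree at most $m_A$. By scaling, this projection is uniformly bounded in $L_q$ and in $L_\infty$. Thus $\|A-\bar A\|_{L_q(\Omega)}\le C\|A-\hat A\|_{L_q(\Omega)}$ and $\|\bar A\|_{L_\infty(\Omega)}\le CM$. Let $\xi$ be the cellwise gradient of the polynomials that attain $E(u,T)$, $T\in\cP$. Then $\bar A\xi$ has degree at most $\ell$, and
\[
A\nabla u-\bar A\xi=(A-\bar A)\nabla u+\bar A(\nabla u-\xi).
\]
H\"older's inequality gives the assertion.
\end{proof}

In \cite{BDN}, $f$ is accessed through a routine \RHS{} that returns piecewise polynomial approximations in $H^{-1}(\Omega)$. Theorem \ref{T:main} covers this situation too.

\begin{cor}[approximate right sides]\label{C:rhs}
Let $\omega:=c_4/(1+(1+M)/r)$ and $\eps>0$. Let $\hat f$ be a piecewise polynomial of degree at most $\ell$ over a partition $\hat\cP$, with $\|f-\hat f\|_{H^{-1}(\Omega)}\le\omega\eps$. Run \FLUX{} with $g=\hat f$ and $F=0$, and stop at the first $k$ with $\eta_k\le\eps$. Then
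\[
\Hn{u-U_k}\le C\eps,\qquad n(\cT_k)\le C_4\Big(n(\hat\cP)+\min\{n(\cP):\cE_0(\cP)\le\omega\eps\}\Big).
\]
\end{cor}

\begin{proof}
The solution $\hat u$ with right side $\hat f$ satisfies $\Hn{u-\hat u}\le\omega\eps/r$. With \eqref{upper} this gives the first bound. If $\cE_0(\cP)\le\omega\eps$, then the total error of the perturbed problem on $\cP\vee\hat\cP$ has no oscillation term, and is at most $\omega\eps+(1+M)\omega\eps/r=c_4\eps$. Either $k=0$ or $\eta_{k-1}>\eps$, so the second bound follows from Theorem \ref{T:main}(ii).
\end{proof}

Assume now, as in \cite[\S4]{BDN}, that $u\in\cA^{s_u}$, $\nabla u\in L_p(\Omega)$, $A\in\cM^{s_A}(L_q(\Omega))$, $f\in\cB^{s_f}(H^{-1}(\Omega))$, and that \RHS{} is class optimal. Take $\ell\ge\max(m-1+m_A,m_f)$. Then $n(\hat\cP)\le C\eps^{-1/s_f}$. Applying Proposition \ref{P:Lq} on the overlay of good partitions for $u$ and $A$, we obtain accuracy $C\eps$ with
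\[
n(\cT_k)\le C\big(\eps^{-1/s_u}+\eps^{-1/s_A}+\eps^{-1/s_f}\big),
\]
where $C$ depends on the norms involved. This is the rate \eqref{BDNrate}. It holds for every admissible $p$, because neither \FLUX{} nor $\omega$ involves $p$.

\begin{remark}[roughness that costs nothing]
There is no converse to Proposition \ref{P:Lq}. Let $-\Delta u=f\in L_2(\Omega)$, and let $A=I+S$, where $S$ is any bounded measurable, symmetric positive semidefinite matrix with $S\nabla u=0$. Then $u$ solves \eqref{problem}, and $\sigma_n$ is the same as for the Laplacian, however slowly $A$ can be approximated.
\end{remark}

If only the size of the final mesh matters, one coarsening step in the manner of \cite{BDD,BD,Vee} removes the data from the bound altogether.

\begin{cor}[the rate $s_u$]\label{C:coarse}
Suppose that $C_U\eta_k\le\eps$. Run the tree algorithm of \S\ref{SS:tree} from $\cT_0$ with $e(T):=E(U_k,T)^2$, and stop at the first $N$ with $e(\cP^N)\le8\eps^2$. Then $\cT:=\CONF(\cP^N)$ and $U:=\GAL(\cT)$ satisfy
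\[
\Hn{u-U}\le C\eps,\qquad n(\cT)\le2C_0\min\{n(\cP):E(u,\cP)\le\eps\}.
\]
In particular, $n(\cT)=O(\eps^{-1/s_u})$ whenever $u\in\cA^{s_u}$, with no further assumption on $A$ or $f$.
\end{cor}

\begin{proof}
On every partition, $E(u,\cdot)$ and $E(U_k,\cdot)$ differ by at most $\Hn{u-U_k}\le\eps$. Thus $E(u,\cT)\le(1+\sqrt8)\eps$, and the error bound follows from \eqref{veeser} and C\'ea's lemma. If $E(u,\cP)\le\eps$, then $e(\cP)\le4\eps^2$. This implies $N\le2n(\cP)$, trivially if $n(\cP)=0$ and by Lemma \ref{L:tree} otherwise. It remains to apply \eqref{closure}.
\end{proof}

\subsection{The flux has to be resolved}\label{SS:lower}
The work behind Corollary \ref{C:coarse} is still governed by $\cE$. For linear elements we show that this cannot be avoided, for any given data, by methods that use the kind of information described in Remark \ref{R:work}. A worst case bound over $L_q$ balls of coefficients appears in \cite[\S4]{BDN}. We use laminates, as in homogenization theory, to construct data that such methods cannot tell apart.

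Let $m=1$ and $\ell=0$. We call $(\tilde A,\tilde F)$ a \emph{rearrangement} of $(A,F)$ over $\cP$ if, on each $T\in\cP$, the two pairs have the same distribution with respect to Lebesgue measure. Then $\tilde A$ satisfies \eqref{eigen}. We denote by $\tilde u$ the solution with data $(\tilde A,\tilde F,g)$.

\begin{theorem}[necessity of the flux term]\label{T:lower}
Let $V\in H^1_0(\Omega)$ be piecewise affine over $\cP$, and let $\Delta$ be the supremum of $\Hn{\tilde u-V}$ over all rearrangements of $(A,F)$ over $\cP$. Then
\[
E(u,\cP)+\|J(u)-\Pi_\cP J(u)\|\le\big(1+M+M\sqrt d\big)\Delta .
\]
\end{theorem}

\begin{proof}
Let $\xi:=J(V)-\Pi_\cP J(V)$. Since $(A,F)$ is a rearrangement of itself, we have $E(u,\cP)\le\Delta$ and $\|J(u)-\Pi_\cP J(u)\|\le\|\xi\|+M\Delta$. It is therefore enough to prove $\|\xi_i\|\le M\Delta$ for each component $\xi_i$. Fix $i$.

For $T\in\cP$, choose a $1$-periodic Borel function $Y_T$ on $\R$ whose distribution on $[0,1)$ is the normalized distribution of $(A,F)$ on $T$. Let $\tau_T(t):=|\{x\in T:x_i<t\}|/|T|$, so that $\tau_T(x_i)$ is uniformly distributed on $[0,1]$. For $j=1,2,\dots$, the formula
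\[
(A^j,F^j)(x):=Y_T\big(j\tau_T(x_i)\big),\qquad x\in T,
\]
defines a rearrangement; let $u^j$ be the corresponding solution. Since $\nabla V$ is constant on each cell, $\xi^j:=A^j\nabla V-F^j-\Pi_\cP J(V)$ has the same distribution as $\xi$ on each cell. On $T$ we have $\xi^j_i=\psi_T(j\tau_T(x_i))$, where $\psi_T$ is $1$-periodic, square integrable over a period, and of mean zero.

Let $\delta>0$. The functions $(\xi_i^j)^2$ have a common distribution and so are uniformly integrable. Hence there are $\chi_T\in C_c^\infty(\operatorname{int}T)$ with $0\le\chi_T\le1$ such that $\chi:=\sum_T\chi_T$ satisfies $\int_\Omega\chi\,(\xi^j_i)^2\ge\|\xi_i\|^2-\delta$ for all $j$. Let $[a_T,b_T]$ be the smallest interval containing the values of $x_i$ on the support of $\chi_T$, and define $v^j\in H^1_0(\Omega)$ by
\[
v^j(x):=\chi_T(x)\int_{a_T}^{x_i}\psi_T\big(j\tau_T(t)\big)\,dt,\qquad x\in\operatorname{supp}\chi_T,
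\]
and by zero elsewhere. On $[a_T,b_T]$ the function $\tau_T$ has a continuous positive derivative. Also $\psi_T(j\,\cdot)\to0$ weakly in $L_2(0,1)$. A change of variables shows that the integrals above are uniformly bounded and tend to zero pointwise. With $\mathbf e_i$ the $i$th unit vector, it follows that
\[
\|v^j\|\to0,\qquad\|\nabla v^j-\chi\,\xi^j_i\,\mathbf e_i\|\to0 .
\]
In particular $\limsup_j\|\nabla v^j\|\le\|\xi_i\|$, and $v^j\to0$ weakly in $H^1_0(\Omega)$. The equation for $u^j$ now gives
\begin{align*}
M\Delta\|\nabla v^j\|&\ge\int_\Omega A^j\nabla(V-u^j)\cdot\nabla v^j\\
&=\int_\Omega\xi^j\cdot\nabla v^j+\int_\Omega\big(\Pi_\cP J(V)\cdot\nabla v^j-gv^j\big)
=\int_\Omega\chi\,(\xi^j_i)^2+o(1).
\end{align*}
Letting $j\to\infty$ and then $\delta\to0$, we obtain $M\Delta\|\xi_i\|\ge\|\xi_i\|^2$, as required.
\end{proof}

To interpret this, let $g$ be piecewise constant over $\cT_0$. Consider any deterministic algorithm that guarantees accuracy $\eps$ for all data satisfying \eqref{eigen}, and that learns about $(A,F)$ only through their distribution on cells of its choice. Mean values, higher moments and local $L_q$ errors of approximation by constants are all of this kind. Suppose that, for our data, it inspects only cells in $\cP\cup\Lambda(\cP)$ and returns a piecewise affine $V\in H^1_0(\Omega)$ over $\cP$. It then returns the same $V$ for every rearrangement over $\cP$, so Theorem \ref{T:lower} gives $\cE(\cP)\le C\eps$. By Theorem \ref{T:main}(ii), \FLUX{} reaches $\eta_k\le C\eps/c_4$ with $n(\cT_k)\le C_4n(\cP)$. Up to constants, therefore, no such algorithm outperforms \FLUX{} on any single problem.

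\section{Interface Problems}\label{S:interface}
We close with rates for coefficients that jump across a closed set $\Gamma$, which is unknown to the algorithm. We assume that, for all $x_0\in\R^d$ and $R,\delta>0$,
\begin{equation}\label{tube}
\big|\{x:|x-x_0|\le R,\ \dist(x,\Gamma)\le\delta\}\big|\le C_\Gamma\,\delta R^{d-1}.
\end{equation}
This holds for finite unions of compact pieces of Lipschitz graphs, which may cross each other. Any $\ell\ge m-1$ is allowed. In this section constants may also depend on the data and on $\theta$, but not on the partitions. We write $n_k:=\#\cT_k-\#\cT_0$ for $k\ge1$.

\subsection{Lipschitz interfaces}
For $d=2$ and piecewise constant $A$, the bound \eqref{BDNrate} is applied in \cite[\S6]{BDN} with $s_A=1/q=1/2-1/p$. The next theorem replaces this by $1/2$ without any higher integrability of $\nabla u$. The telescoping in its proof follows the treatment of compressible matrices by Cohen, Dahmen and DeVore \cite{CDD}.

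\begin{theorem}[rates independent of $p$]\label{T:interface}
Assume \eqref{tube}, and let $A$ be Lipschitz, with a uniform constant, on every cell that does not meet $\Gamma$. Let $g=f\in L_2(\Omega)$, $F=0$ and $u\in\cA^s$, and put $t:=1/(2d-2)$. Then the iterates of \FLUX{} satisfy
\[
\Hn{u-U_k}\le C\begin{cases}n_k^{-\min(s,t)},& s\ne t,\\ n_k^{-t}\,\big(\log(1+n_k)\big)^{1+t},& s=t.\end{cases}
\]
\end{theorem}

\begin{proof}
By Theorem \ref{T:main}(iii), it suffices to prove the corresponding bounds for $\sigma_n$.

We begin with a single cell $T$ and an integer $j\ge0$. By \eqref{tube}, the descendants of $T$ of relative generation $i$ that meet $\Gamma$ have total measure at most $C2^{-i/d}|T|$. There are therefore at most $C2^{i(d-1)/d}$ of them. Refine $T$ uniformly $j$ times, and continue to bisect cells that meet $\Gamma$ until they have relative generation $\lceil jd/(d-1)\rceil$. This takes at most $C2^j$ bisections. The final cells that meet $\Gamma$ have total measure at most $C2^{-2jt}|T|$. On each of the others $A$ varies by at most $C2^{-j/d}$. As $t\le1/d$, the cellwise mean value $\bar A$ satisfies $\|A-\bar A\|_T\le C2^{-jt}|T|^{1/2}$. If $\xi$ is a polynomial field of degree at most $m-1$, then $\|\xi\|_{L_\infty(T)}\le C|T|^{-1/2}\|\xi\|_T$, and so
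\begin{equation}\label{localmult}
\|A\xi-\bar A\xi\|_T\le C2^{-jt}\|\xi\|_T .
\end{equation}

Since $u\in\cA^s$, there are partitions $\cP_i$ with $n(\cP_i)\le2^i$, and piecewise polynomial fields $\xi_i$ of degree at most $m-1$ over them, such that $\|\nabla u-\xi_i\|=E(u,\cP_i)\le C2^{-is}$ for $i\ge0$. Put $\xi_{-1}:=0$ and $\cP_{-1}:=\cT_0$. The difference $\xi_i-\xi_{i-1}$ has norm at most $C2^{-is}$, and is a polynomial on each of the at most $C2^i$ cells of $\cP_i\vee\cP_{i-1}$. We apply \eqref{localmult} to it on each of these cells, with a value $j=j_i$ to be chosen.

Given $N$, let $\cS$ be the overlay of the resulting partitions for $0\le i\le N$ and of the $N$th uniform refinement of $\cT_0$. Then $\osc(\cS)\le C2^{-N/d}$. From $A\nabla u=A(\nabla u-\xi_N)+\sum_{i=0}^NA(\xi_i-\xi_{i-1})$ we obtain
\[
n(\cS)\le C\sum_{i=0}^N2^{i+j_i},\qquad
\cE(\cS)\le C\Big(2^{-Ns}+2^{-N/d}+\sum_{i=0}^N2^{-is-j_it}\Big).
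\]
If $s<t$, take $j_i=\lfloor\beta(N-i)\rfloor$ with $s/t<\beta<1$. If $s>t$, take $j_i=\max(0,\lfloor N-\beta i\rfloor)$ with $1<\beta<s/t$. In both cases the sums are bounded by geometric series, and give $n(\cS)\le C2^N$ and $\cE(\cS)\le C2^{-N\min(s,t)}$. If $s=t$, the choice $j_i=N-i$ gives $n(\cS)\le C(N+1)2^N$ and $\cE(\cS)\le C(N+1)2^{-Nt}$. The bounds for all $n$ follow because $\sigma_n$ is nonincreasing.
\end{proof}

\subsection{Point singularities on the interface}
We do not know whether the logarithm in Theorem \ref{T:interface} is needed. It is not needed for the usual singularities in the plane. The grading below is in the spirit of the heuristic discussion in \cite[\S6.3]{BDN}.

\begin{theorem}[interacting singularities]\label{T:points}
Let $d=2$ and $0<\alpha<1$, and assume \eqref{tube}. Let $Z\subset\overline\Omega$ be finite and nonempty, and put $\varrho(x):=\dist(x,Z)$. Suppose that both $\xi=\nabla u$ and $\xi=J(u)$ are locally Lipschitz in $\Omega\setminus(\Gamma\cup Z)$ and satisfy there
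\[
|\xi|+\varrho\,|\nabla\xi|\le C\varrho^{\alpha-1}.
\]
Then the iterates of \FLUX{} satisfy $\Hn{u-U_k}\le Cn_k^{-1/2}$.
\end{theorem}

\begin{proof}
By Theorem \ref{T:main}(iii), it suffices to find, for each $0<\delta<1$, a partition $\cP$ with $n(\cP)\le C\delta^{-2}$ and $\cE(\cP)\le C\delta$. Let $\varrho_T:=\max_T\varrho$. Starting from $\cT_0$, we bisect a cell $T$ whenever
\begin{equation}\label{grading}
h_T>\delta\varrho_T^{1-\alpha/2},\qquad\text{or}\qquad T\cap\Gamma\ne\emptyset\ \text{ and }\ h_T>\delta^2\varrho_T^{1-\alpha}.
\end{equation}

We first count the bisections. At most $C\min(1,R)^2h^{-2}$ cells satisfy $h/2<h_T\le h$ and $\varrho_T\le R$. By \eqref{tube}, at most $C\min(1,R)h^{-1}$ of them meet $\Gamma$. For the two conditions in \eqref{grading} we may take $R=(h/\delta)^{2/(2-\alpha)}$ and $R=(h/\delta^2)^{1/(1-\alpha)}$, respectively. Summing over all integer powers $h$ of $2$, we find that the number of bisections is at most
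\[
C\delta^{-2}\sum_h\Big[\min\Big\{\Big(\frac\delta h\Big)^2,\Big(\frac h\delta\Big)^{\frac{2\alpha}{2-\alpha}}\Big\}
+\min\Big\{\frac{\delta^2}h,\Big(\frac h{\delta^2}\Big)^{\frac\alpha{1-\alpha}}\Big\}\Big]\le C\delta^{-2}.
\]
The process thus ends with a partition $\cP$ in which no cell satisfies \eqref{grading}.

Since $h_T\le C\delta$ on $\cP$, we have $\osc(\cP)\le C\delta$. Constant fields are gradients of affine functions, so it remains to approximate each of the two fields $\xi$ by piecewise constants with squared error $C\delta^2$.

If $\varrho_T\le2\diam T$, then $\varrho_T\le C\delta\varrho_T^{1-\alpha/2}$, that is, $\varrho_T^\alpha\le C\delta^2$. Approximating $\xi$ by zero on these cells gives a squared error of at most
\[
C\int_{\{\varrho^\alpha\le C\delta^2\}}\varrho^{2\alpha-2}\le C\delta^4 .
\]
On all other cells, $\varrho_T/2\le\varrho\le\varrho_T$. By the Poincar\'e inequality, those that do not meet $\Gamma$ contribute at most
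\[
C\sum_Th_T^2\int_T\varrho^{2\alpha-4}\le C\delta^2\int_\Omega\varrho^{\alpha-2}\le C\delta^2 .
\]
Those that meet $\Gamma$ lie in the set $\{\dist(\cdot,\Gamma)\le C\delta^2\varrho^{1-\alpha}\}$. By \eqref{tube}, its intersection with $\{R/2<\varrho\le R\}$ has measure at most $C\delta^2R^{2-\alpha}$, and there $|\xi|^2\le CR^{2\alpha-2}$. Approximating by zero again and summing over dyadic $R\le2\diam\Omega$, we get the contribution $C\delta^2\sum_RR^\alpha\le C\delta^2$.
\end{proof}

\begin{remark}[checkerboard]
In Kellogg's example \cite{Kel}, $A$ is constant on the four quadrants around a point, and the solution is $v=\varrho^\alpha\mu(\varphi)$ in polar coordinates, with $\mu$ continuous and piecewise smooth. To account for its boundary values, let $\chi\in C_c^\infty(\Omega)$ equal one near the cross point, and take $u=\chi v$, $g=0$ and $F=-A\nabla((1-\chi)v)$. Then $J(u)=A\nabla v$. Theorem \ref{T:points} gives the rate $n^{-1/2}$ for every $\alpha\in(0,1)$ and every position of the interfaces relative to $\cT_0$. For the value $\alpha=1/4$ tested in \cite[\S6.2]{BDN}, the exponent guaranteed by \eqref{BDNrate} is less than $1/8$, while the observed one is $0.47$, and a heuristic argument given there leads to $n^{-1/2}(\log n)^{1/2}$. Our result establishes the full rate for \FLUX; it makes no claim about \DISC{} itself.
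\end{remark}

\end{document}
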